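\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{The}{Theorem}[section]
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\PH}{\mathcal{PH}^\omega_\kappa}
\newcommand{\by}{\mathbf{y}}
\newcommand{\vep}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title[Analytic genericity of ergodicity]{Analytic genericity of ergodicity in conservative partially hyperbolic systems}
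\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Pugh and Shub conjectured that ergodicity is typical among conservative partially hyperbolic diffeomorphisms. We study this problem in the real-analytic topology, where perturbations cannot be localized. We prove that a generic analytic partially hyperbolic diffeomorphism of a closed manifold, volume-preserving or symplectic, is ergodic. It has the Kolmogorov property, its strong foliations are minimal, and the volume is its only Gibbs $u$-state. The center bundle may have any dimension, and no bunching, pinching or dynamical coherence is assumed. The perturbations are generated by trigonometric polynomials. The set we obtain is a dense $G_\delta$; we do not prove that it is open.
\end{abstract}
\maketitle

\section{Introduction}
The aim of this paper is to show that ergodicity is generic among real-analytic conservative partially hyperbolic diffeomorphisms.

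Two classical theories give opposite answers to the question of whether a typical conservative system is ergodic. KAM theory produces open sets of non-ergodic systems, whereas smooth conservative Anosov systems are all ergodic. Pugh and Shub \cite{PS1,PS2} conjectured that partial hyperbolicity is enough for the second behavior to prevail: ergodicity should hold on a $C^k$ open and dense set of volume-preserving partially hyperbolic diffeomorphisms, for $k\ge2$. The symplectic version of this statement is a strong form of Arnold diffusion. For the product of an Anosov map and an integrable map, it says that after a typical perturbation almost every orbit comes close to every value of the actions. As in the diffusion problem, the natural examples are analytic, and one would like the perturbation to be small on a complex neighborhood of the phase space.

We prove genericity in this analytic sense, for all partially hyperbolic diffeomorphisms, in both the volume-preserving and the symplectic class.

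Let us recall the earlier work. Burns and Wilkinson \cite{BW} showed that essential accessibility and center bunching imply ergodicity. The Pugh--Shub conjecture was proved for one-dimensional center in \cite{RRU}, and with $C^1$ density in \cite{ACW}. See \cite{ABW} for $C^1$ generic symplectic maps. For $C^k$ density with $k\ge2$ and a larger center, the published results need extra structure. Classes with two-dimensional center are treated in \cite{HS,AV,LP}. The closest result to ours is due to Leguil and Zhang \cite{LZ}, who allow any center dimension. They assume dynamical coherence, center bunching, strong pinching, and either a uniformly compact center foliation or $C^1$ center-stable and center-unstable bundles. For recent criteria of stable ergodicity see \cite{AU,Co}. For minimality of strong foliations and uniqueness of Gibbs $u$-states see \cite{ACW2,COP}, and for robust transitivity of symplectic maps see \cite{NP,Pa}.

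The general density theorems for ergodicity just quoted use perturbations with small support. They do not pass to the analytic topology, since a $C^k$ open and dense set need not be dense for an analytic norm. Analytic genericity is known for the Kupka--Smale property \cite{BT} and for the existence of diffusing orbits in several settings \cite{GT,CL,DZ}. We know of no general result of this kind for ergodicity.

We use trigonometric perturbations, following Chen and de la Llave \cite{CL}. They reduce diffusion to a condition on an explicit integral, and then obtain that condition by adding trigonometric potentials. This works because the relevant orbit crosses some small region exactly once, and trigonometric functions detect whatever a bump function in that region detects \cite[Lemma 4.2]{CL}. They also observe that the condition fails only in infinite codimension. Both ideas have quantitative analogues here, for orbits whose length $n$ tends to infinity. There are two main points.

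(I) \emph{A trigonometric polynomial of degree $o(n)$ can act on a single step of a typical orbit of length $n$.} Interpolating one point at a time, as in the work of Kaloshin and Hunt \cite{KH}, needs degree of order $n$. It therefore costs a factor $e^{Cn}$ in an analytic norm, which is too much for us. But long unstable discs spread like sets of dimension greater than one, even when $\dim E^u=1$. A typical orbit thus splits into few well separated subsets, and on each of them one can interpolate cheaply, in the manner of Ingham \cite{In}.

(II) \emph{Any fixed number of orbits can be moved independently.} This gives moment estimates of every order, which play the role of infinite codimension. They allow us to treat all stable and unstable discs at once. Apart from partial hyperbolicity, the only information used about the center dynamics is that volume is preserved.

We deduce that the indicator function of an invariant set agrees almost everywhere with a continuous function. Obtaining regularity of a measure by averaging over parameters is the transversality method; see \cite{PSc}, and \cite{Ts} for partially hyperbolic surface endomorphisms.

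\section{Setup and Main Result}

\subsection{Notation and assumptions}
Let $M$ be a closed connected real-analytic manifold of dimension $d\ge2$, with either an analytic volume form or an analytic symplectic form. Let $m$ be the associated probability measure. A diffeomorphism is \emph{conservative} if it preserves $m$ in the first case, and the symplectic form in the second. By Grauert's theorem \cite{Gr} we may regard $M$ as an analytic submanifold of $\R^N$ contained in $[-1,1]^N$. Distances are Euclidean unless stated otherwise.

We consider maps $f$ with the following properties.
\begin{itemize}
\item[\bf(H1)] $f$ is a conservative $C^\infty$ diffeomorphism of $M$.
\item[\bf(H2)] There are a Riemannian metric and a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s,E^u\neq0$, such that all unit vectors $v^*\in E^*_x$ satisfy
\[\|Df\,v^s\|<1<\|Df\,v^u\|,\qquad \|Df\,v^s\|<\|Df\,v^c\|<\|Df\,v^u\|.\]
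\end{itemize}

Let $M_\kappa\subset\CC^N$ be the set of points of the complexification of $M$ at distance less than $\kappa$ from $M$. Fix $\kappa_0>0$ such that the given form extends to a nondegenerate holomorphic form on $M_{\kappa_0}$, and $M_\kappa$ is relatively compact in $M_{\kappa_0}$ for $\kappa<\kappa_0$. Write $\|\cdot\|_\kappa$ for the supremum norm on $M_\kappa$.

Consider the conservative diffeomorphisms that extend holomorphically to some $M_{\kappa'}$ with $\kappa'>\kappa$. Their closure for $\|\cdot\|_\kappa$ is a complete metric space of analytic conservative diffeomorphisms. We denote by $\PH$ its open subset defined by {\bf(H2)}. It is a Baire space. Every analytic map satisfying {\bf(H1)--(H2)} belongs to $\PH$ for small $\kappa$.

Let $J^u$ be the Jacobian of $f$ along $E^u$. For $x,y$ in the same strong unstable leaf put
\[\Delta(x,y)=\prod_{i\ge1}\frac{J^u(f^{-i}x)}{J^u(f^{-i}y)}.\]
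A \emph{$u$-measure} is a probability measure, not necessarily invariant, whose conditional measures on local strong unstable leaves have densities proportional to $\Delta(x,\cdot)$. The invariant $u$-measures are the Gibbs $u$-states of Pesin and Sinai \cite{PSi}. An \emph{$s$-measure} is a $u$-measure of $f^{-1}$. By absolute continuity of the strong foliations, $m$ is both.

\subsection{Main Result}
\begin{The}\label{main}
Let $0<\kappa<\kappa_0$. There is a dense $G_\delta$ subset of $\PH$ all of whose elements $f$ have the following properties.
\begin{enumerate}
\item $(f,m)$ has the Kolmogorov property. In particular it is ergodic and mixing.
\item $m$ is the only $u$-measure and the only $s$-measure of $f$.
\item Every strong stable leaf and every strong unstable leaf is dense in $M$.
\end{enumerate}
\end{The}

\begin{Rem}
We do not show that these maps are \emph{stably} ergodic. So the theorem gives the density in the Pugh--Shub conjecture, in the analytic topology and with no additional hypothesis, but not the openness.
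\end{Rem}

Density comes from an almost sure statement, in which the unperturbed map need only be smooth.

\begin{The}\label{random}
Let $f_0$ satisfy {\bf(H1)--(H2)}, and let $0<\kappa<\kappa_0$ and $\vep>0$. Let $h$ be the random analytic conservative diffeomorphism defined in \eqref{defh}, with $q_0$ large enough. Then $\|h^{\pm1}-\id\|_\kappa<\vep$, and almost surely $m$ is the only $u$-measure of $f_0\circ h$.
\end{The}

Theorem \ref{main} applies directly to the standard examples.

\begin{Cor}
Let $f_0$ be a toral automorphism with an eigenvalue off the unit circle, or the product of an analytic conservative Anosov map and the identity of a closed connected analytic manifold with an analytic form of the same type. For small $\kappa$, a generic conservative map near $f_0$ in $\PH$ is ergodic.

The same holds, among symplectic maps, for the product of a hyperbolic symplectic toral automorphism and the twist map $(I,\varphi)\mapsto(I,\varphi+I)$ of $\T^k\times\T^k$. In this case the actions $I$ equidistribute along almost every orbit of the perturbed map.
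\end{Cor}

Pugh and Shub asked about generic perturbations of the first two kinds of maps in the $C^k$ topology. See \cite[Section 1.2]{LZ}, where the questions are answered under a pinching condition.

\subsection{Organization of the paper}
Section \ref{mech} introduces a condition {\bf(H3)} on a family of integrals and states that it implies uniqueness of the $u$-measure. Section \ref{proof} shows that {\bf(H3)} holds for almost every analytic perturbation and proves the main theorems. Appendix \ref{appA} contains the estimates for unstable discs. Appendix \ref{appB} proves the remaining statements of Section \ref{mech}.

\section{Strong foliations and a mechanism for ergodicity}\label{mech}
Fix $f_0$ satisfying {\bf(H1)--(H2)}. In a small $C^2$ neighborhood of $f_0$ there are common invariant unstable and stable cone fields. There is $\lambda<1$ such that they are expanded at least by $\lambda^{-1}$ under $f$ and $f^{-1}$, respectively. Let $L>e$ bound the Lipschitz constants of $f^{\pm1}$, for both the Euclidean and the Riemannian distance. Put
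\[\gamma=\frac{\log(1/\lambda)}{27\log L}\in\Big(0,\frac1{27}\Big].\]
Let $\cF$ be a set of conservative maps in this neighborhood which is bounded in every $C^k$ norm. All constants are uniform over $f\in\cF$. The chain rule gives $\|f^{\pm i}\|_{C^k}\le C_kL^{ki}$.

\subsection{Local leaves and plaques}
The facts recalled here are standard; see \cite{HPS,BP,PSi} and \cite[Chapter 11]{BDV}. Let $d_u=\dim E^u$. Fix finitely many small charts $(-4,4)^d\to M$ in which $E^u$ is almost parallel to $\R^{d_u}\times0$. We require that their \emph{cores}, the images of $(-1,1)^d$, cover $M$. Fix a smooth partition of unity with one function $\vartheta$ for each chart, positive exactly on the core.

For $\zeta\in[-2,2]^{d-d_u}$, the local strong unstable leaf through $(0,\zeta)$ is a graph over $(-3,3)^{d_u}$. These leaves cover the core. On the part of the leaf above $[-1,1]^{d_u}$, take the probability measure with density proportional to $\Delta$, and let $\nu^u_\zeta$ be its product with $\vartheta$. The graphs and the densities have uniformly bounded derivatives of every order, and they depend continuously on $(f,\zeta)$. A probability $\mu$ is a $u$-measure if and only if, in each chart,
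\begin{equation}\label{disint}
\vartheta\mu=\int\nu^u_\zeta\,d\widehat\mu(\zeta)\qquad\text{for some measure $\widehat\mu$ of mass at most }1.
\end{equation}
One can take for $\widehat\mu$ the image under $\zeta$ of the restriction of $\mu$ to the union of these parts of leaves. The set of $u$-measures is preserved by $f_*^{\pm1}$.

Let $\cB^u$ be the $\sigma$-algebra of sets whose indicator is almost everywhere constant on $m$-almost every local strong unstable leaf. A probability $\mu\ll m$ is a $u$-measure if and only if $d\mu/dm$ is $\cB^u$-measurable.

A \emph{$u$-graph} is the graph, in one of the charts, of a $C^2$ map over $(-2,2)^{d_u}$ that is tangent to the unstable cones and has $C^2$ norm below a fixed constant. We choose the constant so that the local leaves of all $f\in\cF$, and their small translates, define $u$-graphs. A \emph{$u$-plaque of size} $\rho\in(0,2]$ is the lift to a $u$-graph of normalized Lebesgue measure on a cube of side $\rho$ in $[-3/2,3/2]^{d_u}$.

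Replacing $f$ by $f^{-1}$ defines stable charts, $\nu^s_\zeta$, $\cB^s$ and $s$-plaques. The next lemma holds equally for $s$-plaques and $f^{-1}$. It is proved in Appendix \ref{appA}.

\begin{Lem}\label{geom}
Let $f\in\cF$, let $\sigma$ be a $u$-plaque of size $\rho$, and let $t>0$ be small.
\begin{itemize}
\item[(a)] If $\rho=2$ and $0\le i<j$, then $\sigma\{x:|f^ix-f^jx|\le t\}\le Ct$. If also $j-i\ge C\log(1/t)$, this measure is at most $Ct^{1+9\gamma}$.
\item[(b)] Let $Y\subset M$ be finite, with $n\,\#Y\le t^{-1/2}$. Consider the points $x$ such that $\dist(f^ix,Y)\le t$ for at least $k$ of the times $1\le i\le n$ with $\lambda^i\le\rho$. They form a set of $\sigma$-measure at most $\lambda^{k/6}$.
\end{itemize}
\end{Lem}

\subsection{Well distributed orbits}
The \emph{level} $q$ ranges over large powers of $2$. Put
\[r=e^{-q},\qquad \delta=q^{-1/3},\qquad \eta=q^{-5},\qquad \ell=\Big\lfloor\frac{q}{20\log L}\Big\rfloor,\qquad n=n_0q.\]
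The integer $n_0$ is fixed, and so large that for large $q$
\begin{equation}\label{scales}
\lambda^{(n-\ell)/6}\le r^{3d};\qquad\text{we also have}\qquad L^\ell\le r^{-1/20},\quad \lambda^\ell\le r^\gamma.
\end{equation}
Constants never depend on $q$. Fix a smooth function $\beta:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define
\begin{gather*}
\cE(x_0,\dots,x_{n-1})=\sum_{i<j}\Big[q^{2\gamma-5/3}\beta\big(|x_i-x_j|/\delta\big)+2\beta\big(|x_i-x_j|/\eta\big)\Big],\\
\chi(x)=\beta\big(\cE(x,fx,\dots,f^{n-1}x)\big).
\end{gather*}
If $\chi(x)>0$, the points $x,\dots,f^{n-1}x$ are more than $\eta$ apart, and at most $2q^{5/3-2\gamma}$ pairs of them are within distance $\delta$.

Most orbits are of this kind. Indeed $1-\chi\le\cE$. By Lemma \ref{geom}(a), the mean of $\cE$ on a plaque of size $2$ is at most
\[Cq^{2\gamma-5/3}\big(n\log q+n^2\delta^{1+9\gamma}\big)+Cn^2\eta\le Cq^{-\gamma}.\]
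Thus every $u$-plaque $\sigma$ and every $s$-plaque $\tau$ of size $2$ satisfy
\begin{equation}\label{bad}
\int(1-\chi)\,d\sigma\le Cq^{-\gamma},\qquad \int(1-\chi)\circ f^{-n}\,d\tau\le Cq^{-\gamma}.
\end{equation}

\subsection{The criterion}
A \emph{kernel} is a smooth real function $K$ on $\R^d$, supported in the unit ball, with integral $1$. It may change sign. Put $K_t=t^{-d}K(\cdot/t)$. For a measure $\tau$ supported in the closed core of a stable chart, define a function $\psi_\tau$ on $M$ by
\[\psi_\tau\,m=\tau*(K_r-K_{r^2}),\]
where the convolution is taken in the chart. Our condition says that the well distributed part of an iterated unstable leaf looks the same at the scales $r$ and $r^2$ around any stable leaf.
\begin{itemize}
\item[\bf(H3)] There are a kernel $K$ and constants $c,C>0$ such that, for all large $q$ and all the measures $\sigma=\nu^u_\zeta$ and $\tau=\nu^s_{\zeta'}$ of $f$,
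\[\Big|\int\chi\cdot\psi_\tau\circ f^n\,d\sigma\Big|\le Cr^c.\]
\end{itemize}

\begin{The}\label{criterion}
If $f\in\cF$ satisfies {\bf(H3)}, then $m$ is its only $u$-measure.
\end{The}

\begin{Pro}\label{conseq}
Let $f$ satisfy {\bf(H1)--(H2)}. If $m$ is its only $u$-measure, then $(f,m)$ has the Kolmogorov property and every strong unstable leaf is dense. The maps in $\PH$ whose only $u$-measure is $m$ form a $G_\delta$ set. The same statements hold for $s$-measures and strong stable leaves.
\end{Pro}

Both are proved in Appendix \ref{appB}.

\section{Proof of main result}\label{proof}

\subsection{The perturbations}
A real trigonometric polynomial $P$ on $\R^N$, of period $2\pi$, restricts to an analytic function on $M$. In the symplectic case we associate with $v=P$ its Hamiltonian vector field $X_v$. In the volume-preserving case we take a family $v=(P_\alpha)$, indexed by the subsets $\alpha\subset\{1,\dots,N\}$ with $d-2$ elements. We let $X_v$ be the vector field whose contraction with the volume form is $\sum_\alpha dP_\alpha\wedge dx_\alpha$. In both cases $X_v$ is conservative. Its value at $y$ depends linearly on the differentials of the polynomials at $y$, and can be any vector of $T_yM$. Let $h_v$ be its time-one map.

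Let $V_q$ be the space of those $v$ of degree at most $q^{1-\gamma/3}$, with the Euclidean norm $|v|$ of the Fourier coefficients. Put
\[a=a_q=\exp(-q^{1-\gamma/4}),\qquad \varphi(v)=\beta\big(1+(|v|-a)/a^2\big).\]
Thus $\varphi=1$ for $|v|\le a$, and $\varphi=0$ for $|v|\ge a+a^2$. Normalize Lebesgue measure $dv$ on $V_q$ so that $\int\varphi\,dv=1$. Since $\dim V_q\le Cq^N$, for large $q$ we have
\begin{equation}\label{ball}
\int_{|v|\le a+2a^2}dv\le(1+2a)^{\dim V_q}\le2.
\end{equation}
Choose $v_q\in V_q$ independently, with law $\varphi\,dv$, and set
\begin{equation}\label{defh}
h=h_{v_{q_0}}\circ h_{v_{2q_0}}\circ h_{v_{4q_0}}\circ\cdots,\qquad f=f_0\circ h.
\end{equation}
On any $M_{\kappa'}$ with $\kappa'<\kappa_0$, the field $X_v$ and its derivative are bounded by $\exp(Cq^{1-\gamma/3})|v|$. For $|v_q|\le2a_q$ these bounds are summable in $q$. So for large $q_0$ the composition and its inverse converge on $M_\kappa$, and $\|h^{\pm1}-\id\|_\kappa<\vep$. From now on $\cF$ is the set of all maps $f$ in \eqref{defh} with $|v_q|\le2a_q$ for every $q$.

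\begin{The}\label{H3}
Almost surely $f$ satisfies {\bf(H3)}, with $c=\gamma/300$.
\end{The}

We work at one large level $q$ and fix the parameters of all other levels. Our estimates are uniform in those parameters. Write $V=V_q$, $v=v_q$ and
\[f=f_v=g_1\circ h_v\circ g_2.\]
The map $g_2$ collects the higher levels, so it is $a$-close to the identity in $C^1$. On $M$ we have $\|X_v\|_{C^k}\le q^{C_k}|v|$. Note that $1/a$ grows faster than any power of $q$ and slower than any positive power of $1/r$. We call a quantity \emph{negligible} if it is $O(r^B)$ for every $B$. Multiplication by $C^n$ preserves this property.

\subsection{Acting on one step of an orbit}
\begin{Lem}\label{peak}
Let $0<t<1$, let $S\subset[-1,1]^N$ be $t$-separated, and let $y\in S$. There is a real trigonometric polynomial of degree at most $C/t$, bounded by $2$, that equals $1$ at $y$ and vanishes on $S\setminus\{y\}$.
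\end{Lem}
\begin{proof}
Consider the product of powers of Fej\'er kernels
\[T(x)=\prod_{j=1}^N\Big(\frac{\sin(kx_j/2)}{k\sin(x_j/2)}\Big)^{2N}.\]
It has degree at most $Ck$ and satisfies $0\le T\le T(0)=1$. On $[-2,2]^N$ we have $T(x)\le C(k|x|)^{-2N}$. Since $S$ is $t$-separated, the off-diagonal entries in each row of the symmetric matrix $(T(w-w'))_{w,w'\in S}$ sum to at most $C(kt)^{-2N}$. Take $k$ of order $1/t$ so that this is at most $1/2$. The inverse matrix then has norm at most $2$ on $\ell^1$. Hence some combination $\sum_wc_wT(\cdot-w)$ with $\sum|c_w|\le2$ has the required values.
\end{proof}

Call a finite set \emph{sparse} if at most $2q^{5/3-2\gamma}$ pairs of its points are within distance $\delta/2$. The next lemma is our substitute for a bump function.

\begin{Lem}\label{control}
Fix $p$ and let $q$ be large. Let $Y\subset M$ be a union of $p$ sparse sets, and let $y\in M$ satisfy $\dist(y,Y)\ge\eta/2$. There is a linear map $Z:T_yM\to V$, of norm at most $a^{-1/10}$, with the following property. If $|t|\le1$ and $|v|,|v+Zt|\le2a$, then $R=f_v^{-1}\circ f_{v+Zt}$ satisfies
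\begin{align}
|R^{\pm1}(x)-x|&\le\exp(-q^{1+\gamma/5})&&\text{if }\dist(x,Y)\le\sqrt a,\label{fix}\\
|R^{\pm1}(x)-x\mp t|&\le|t|/4&&\text{if }|x-y|\le\sqrt a.\label{move}
\end{align}
\end{Lem}
\begin{proof}
We first construct a trigonometric polynomial $Q$ with
\begin{equation}\label{Q}
Q(y)=1,\qquad Q|_Y=0,\qquad \deg Q\le Cq^{1-\gamma},\qquad \sup_{\R^N}|Q|\le\exp(Cq^{1-\gamma}\log q).
\end{equation}
By taking a product of $p$ polynomials, we may assume that $Y$ is sparse. Put $k_0=\lceil q^{2/3-\gamma}\rceil$. Call a point of $Y$ \emph{crowded} if at least $k_0$ other points of $Y$ lie within $\delta/2$ of it. There are at most $4q^{1-\gamma}$ crowded points. At most $k_0$ uncrowded points lie within $\delta/4$ of $y$. For each point $w$ of these two kinds we use the factor
\[\frac{\sum_j(1-\cos(x_j-w_j))}{\sum_j(1-\cos(y_j-w_j))},\]
which has degree one and is bounded by $C\eta^{-2}$.

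A greedy coloring splits the remaining points into $k_0$ classes, each $\delta/2$-separated. A class together with $y$ is $\delta/4$-separated, so Lemma \ref{peak} gives a factor of degree at most $C/\delta$ for it. Since $k_0/\delta\le2q^{1-\gamma}$, the product of all the factors satisfies \eqref{Q}.

Given $t$, choose $S_t\in V$ built from the functions $\sin(x_j-y_j)$, linear in $t$, with $|S_t|\le C|t|$ and $X_{S_t}(y)=t$. Define
\[Zt=Q^kS_t,\qquad k=\lceil q^{\gamma/2}\rceil.\]
Its degree is at most $Cq^{1-\gamma/2}$, so $Zt\in V$. Its norm is at most $\exp(Cq^{1-\gamma/2}\log q)|t|\le a^{-1/10}|t|$. Because $S_t$ vanishes at $y$, we have $X_{Zt}(y)=t$. Hence
\[|X_{Zt}-t|\le a^{1/3}|t|\quad\text{within }2\sqrt a\text{ of }y.\]
Bernstein's inequality and \eqref{Q} give $|\nabla Q|\le a^{-1/10}$. So $|Q|\le a^{1/3}$ within $2\sqrt a$ of $Y$, and
\[|X_{Zt}|\le a^{k/4}\le\exp(-q^{1+\gamma/4}/4)\quad\text{within }2\sqrt a\text{ of }Y.\]

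Finally, $R=g_2^{-1}\circ h_v^{-1}\circ h_{v+Zt}\circ g_2$. The fields $X_v$ and $X_{v+Zt}$, and the map $g_2^{-1}\circ h_v^{-1}-\id$, are $O(a^{3/4})$ in $C^1$. Consider the trajectory of $X_{v+Zt}$ from $g_2(x)$ over unit time. It stays within $\sqrt a$ of $x$. By Gronwall's inequality, $R(x)-x$ is the mean of $X_{Zt}$ along this trajectory, up to an error $O(a^{3/4})$ times the maximum of $|X_{Zt}|$ along it. This proves \eqref{fix} and \eqref{move} for $R$. For $R^{-1}$, exchange $v$ and $v+Zt$.
\end{proof}

We apply the lemma to discretized orbits. Fix a finite set $\cN\subset M$ and a smooth partition of unity $(\xi_w)_{w\in\cN}$, with $\xi_w$ supported in $B(w,a)$ and $\|\xi_w\|_{C^k}\le C_ka^{-k}$. We can arrange that each ball of radius $2a$ contains at most $C_0$ points of $\cN$, where $C_0$ depends only on $M$.

A \emph{configuration} is an array $\by=(y^l_i)\in M^{pn}$, with $1\le l\le p$ and $0\le i<n$. Distances between configurations are measured entry by entry. An \emph{itinerary} is a configuration $I=(w^l_i)$ with entries in $\cN$. The functions $\xi_I(\by)=\prod\xi_{w^l_i}(y^l_i)$ sum to $1$. Each configuration lies within $2a$ of at most $C_0^{pn}$ itineraries.

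A tuple $(x^1,\dots,x^p)\in M^p$ has the \emph{orbit configuration} $(f^ix^l)$. We call the site $(l,i)$ \emph{free} if $f^ix^l$ is more than $\eta$ away from all entries of the other $p-1$ orbits. Suppose that $\chi(x^l)>0$ for all $l$, that $(l,i)$ is free, and that $I$ is within $2a$ of the orbit configuration. Then Lemma \ref{control} applies with $y=w^l_i$ and with $Y$ the set of the other entries of $I$. We fix one choice of $Z$ for each such itinerary and site. In particular $Z$ does not depend on $v$.

\subsection{An upper bound for the density}
Let $\rho$ be the power of $1/2$ with $\lambda^{\ell/2}\le\rho<2\lambda^{\ell/2}$, and let $c=\gamma/300$.

\begin{Pro}\label{flat}
Fix a $u$-plaque $\sigma$ of size $\rho$. Outside a set of $v$ of negligible probability, the measure $f^n_*(\chi\sigma)$ gives mass at most $Cr^{-c}t^d$ to every ball of radius $t\ge r^2$.
\end{Pro}
\begin{proof}
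Cover $M$ with bounded overlap by at most $Cr^{-2d}$ balls of radius $r^2$. Fix one of them, $B$, and put $E=\{x:\chi(x)>0,\ f^nx\in B\}$. It is enough to show that $\PP(\sigma(E)>r^{2d-c})$ is negligible.

\textbf{Step 1:} Fix $p$, points $x^1,\dots,x^p$, and times $0\le i_1,\dots,i_p<n$. We claim that
\begin{equation}\label{claim}
\PP\big(x^l\in E\text{ and }(l,i_l)\text{ is free, for all }l\big)\le\big(Ca^{-3d}r^{2d}\big)^p.
\end{equation}
Put $\vep_1=L^{-n}r^2$. If $f^nx^l\in B$, then the points $z$ with $|f^{i_l}x^l-f^{i_l-n}z|\le\vep_1$ lie in the doubled ball $2B$. \emph{Since $f$ preserves $m$}, they form a set of measure at least $\vep_1^d/C$.

Fix $z^1,\dots,z^p\in2B$ and put $G_l(v)=f_v^{i_l}x^l-f_v^{i_l-n}z^l$. Let $\Omega$ be the set of $v$ with $|v|\le a+a^2$ for which the event in \eqref{claim} occurs and $|G_l(v)|\le\vep_1$ for all $l$. By Fubini's theorem, \eqref{claim} follows once we show that
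\begin{equation}\label{Omega}
\int_\Omega dv\le4\,(3\vep_1/a^3)^{dp}.
\end{equation}

Define a configuration $\by(v)$ of broken orbits by
\[y^l_i=f_v^ix^l\quad(i\le i_l),\qquad y^l_i=f_v^{i-n}z^l\quad(i>i_l).\]
For $v\in\Omega$ it is within $r^2$ of the orbit configuration. Consider an itinerary $I$ such that $\xi_I\circ\by$ does not vanish identically on $\Omega$. Let $Z_l$ be the map attached to $I$ and the site $(l,i_l)$. Put $Z^It=\sum_lZ_lt_l$, where $t=(t_1,\dots,t_p)$ ranges over the product of the balls $|t_l|\le a^3$. Then $|Z^It|\le a^2$. Let $dt$ be normalized Lebesgue measure on this product. Translation invariance of $dv$ gives
\begin{equation}\label{shift}
\int_\Omega dv=\int_V\sum_I\int\big(1_\Omega\cdot\xi_I\circ\by\big)(v+Z^It)\,dt\,dv.
\end{equation}

Fix $v$ and $I$, and suppose that the integrand is nonzero at $t=t^0$. Then $|v|\le a+2a^2$. We pass from $t^0$ to any other $t$ by changing the $t_l$ one at a time, using Lemma \ref{control}. The computation of $\by$ uses only the steps from time $i$ to time $i+1$ with $i\ne i_l$, forward or backward. By \eqref{fix} and induction along the orbits, $\by$ changes by a negligible amount. The one remaining step enters $G_l$, and \eqref{move} shows that
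\[\big|G_l(v+Z^It)-G_l(v+Z^It^0)\big|\ge\tfrac34|t_l-t_l^0|-\text{negligible}.\]
So the integrand vanishes unless $|t_l-t_l^0|\le3\vep_1$ for all $l$. Taking $t=0$, we also see that $\by(v)$ is within $2a$ of $I$, and that the integrand is at most $\xi_I(\by(v))$ plus a negligible term.

Hence at most $C_0^{pn}$ itineraries contribute for a given $v$, and the sum over $I$ in \eqref{shift} is at most $2(3\vep_1/a^3)^{dp}$. Together with \eqref{ball}, this proves \eqref{Omega}.

\textbf{Step 2:} Fix $v$ and all points of a tuple except $x^l$. Apply Lemma \ref{geom}(b) with $t=\eta$, with $Y$ the union of the other orbits, and with the times $\ell\le i<n$. By \eqref{scales}, the points $x^l$ whose orbit has no free site have measure at most $r^{3d}$.

Suppose that $\sigma(E)>r^{2d-c}$. Then the tuples in $E^p$ in which every orbit has a free site have $\sigma^{\otimes p}$-measure at least
\[\sigma(E)^p-p\,r^{3d}\sigma(E)^{p-1}\ge\tfrac12r^{(2d-c)p}.\]
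By \eqref{claim}, the expected measure of this set of tuples is at most $(Cna^{-3d}r^{2d})^p$. Markov's inequality gives
\[\PP\big(\sigma(E)>r^{2d-c}\big)\le2(Cna^{-3d}r^c)^p\le r^{cp/2}\]
for large $q$. Since $p$ is arbitrary, this probability is negligible.
\end{proof}

\subsection{Genericity of condition (H3)}
\begin{proof}[Proof of Theorem \ref{H3}]
Write $F(\sigma,\tau)=\int\chi\cdot\psi_\tau\circ f^n\,d\sigma$. The proof has four steps.

\textbf{Step 1:} We reduce to finitely many pairs $(\sigma,\tau)$ that do not depend on $v$. Cut $[-1,1)^{d_u}$ into cubes of side $\rho$. A \emph{$u$-piece} is $\rho^{-d_u}$ times the part above one cube of a measure $\nu^u_\zeta$ of some map in $\cF$. It is at most $C$ times a $u$-plaque of size $\rho$. Define $s$-pieces in the same way. Each $\nu^u_\zeta$ or $\nu^s_\zeta$ is a constant times the average of its pieces. So it is enough to bound $F$ on pieces.

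A piece is described by a graph and a density over its cube. We have $\|\psi_\tau\|_{C^0}\le Cr^{-2d}$ and $\|\psi_\tau\|_{C^1}\le Cr^{-2d-2}$, and $\chi$ has Lipschitz constant at most $q^CL^n$. Hence changing the graphs and densities by at most $\vep_2=L^{-n}r^{2d+4}$ changes $F$ by at most $r$, for large $q$.

The number $\vep_2$ exceeds a fixed power of $\rho$. Up to this precision, a piece is therefore determined by its chart, its cube, and Taylor polynomials of fixed degree with bounded coefficients. Rounding the coefficients, we get a deterministic family of at most $r^{-C_1}$ pairs of pieces that is $\vep_2$-dense among all pairs. The constant $C_1$ does not depend on the kernel.

Fix an even $p$ with $cp\ge C_1+1$. We shall find a kernel such that every fixed pair of pieces satisfies
\begin{equation}\label{moment}
\EE\,F^p\le3r^{2cp}
\end{equation}
for large $q$. Then, with probability at least $1-3r$, we have $|F|\le r^c$ on the whole finite family. The Borel--Cantelli lemma gives {\bf(H3)}.

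We take a kernel whose moments of orders $1,\dots,A-1$ vanish, where $A$ is chosen in Step 4. By Taylor's formula,
\begin{equation}\label{vanish}
\Big|\int\psi_\tau\,W\,dm\Big|\le Cr^A\|W\|_{C^A}\qquad\text{for all smooth }W.
\end{equation}

\textbf{Step 2:} We split the moment. Write $\psi=\psi_\tau$. Call a site $(l,i)$ \emph{late} if $\ell/2\le n-i\le\ell$. On configurations define
\[\theta_{l,i}(\by)=\prod_{l'\ne l}\prod_{i'}\Big(1-\beta\big(|y^l_i-y^{l'}_{i'}|/\eta\big)\Big),\qquad \Theta=\prod_{(l,i)\text{ late}}(1-\theta_{l,i}).\]
If $\theta_{l,i}>0$, the site $(l,i)$ is free. If $\Theta>0$, every late site lies within $2\eta$ of another orbit. Evaluating $\Theta$ on orbit configurations, write $F^p=F_1+F_2$, where
\[F_1=\int\Theta\prod_l\chi(x^l)\psi(f^nx^l)\,d\sigma^{\otimes p},\qquad F_2=\int(1-\Theta)\prod_l\chi(x^l)\psi(f^nx^l)\,d\sigma^{\otimes p}.\]

\textbf{Step 3:} We show that $\EE|F_1|\le2r^{2cp}$. We always have $|F_1|\le Cr^{-2dp}$. So we may assume that the conclusion of Proposition \ref{flat} holds for $\sigma$, and it suffices to prove that then $|F_1|\le r^{2cp}$. Put $\nu=\chi\,|\psi\circ f^n|\,\sigma$. We have
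\[|\psi(z)|\le C\sum_{t\in\{r,r^2\}}t^{-d}\,\tau(B(z,Ct)).\]
By Fubini's theorem and Proposition \ref{flat}, every Borel set $S$ satisfies
\begin{equation}\label{transfer}
\nu(f^{-n}S)\le Cr^{-c}\,\tau\{z:\dist(z,S)\le Cr\}.
\end{equation}
In particular $\nu(M)\le Cr^{-c}$.

Let $Y$ have at most $pn$ points. Let $S$ be the set of $z$ such that $\dist(f^{-j}z,Y)\le2\eta$ for at least $\ell/4$ values of $j\in[\ell/2,\ell]$. Since $CL^\ell r\le\eta$, the points within $Cr$ of $S$ have the same property with $3\eta$. Lemma \ref{geom}(b) for $f^{-1}$, together with \eqref{scales} and \eqref{transfer}, gives
\begin{equation}\label{gain}
\nu(f^{-n}S)\le Cr^{-c}\lambda^{\ell/24}\le Cr^{-c+\gamma/24}.
\end{equation}

Consider a tuple with $\Theta>0$. To each late site assign a partner, namely the index of another orbit that passes within $2\eta$ of it. Select each index $1,\dots,p$ independently with probability $1/2$. With probability at least $1/4$, a given index is selected and at least half of its late sites have unselected partners. So there is a set $\Lambda$ of at least $p/4$ indices, each of which has at least $\ell/4$ late sites within $2\eta$ of the orbits indexed outside $\Lambda$.

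For each of the at most $2^p$ sets $\Lambda$, integrate first over the variables indexed by $\Lambda$ and use \eqref{gain}. Since $\gamma/96>3c$, we obtain for large $q$
\[|F_1|\le2^p(Cr^{-c})^p\,r^{\gamma p/96}\le r^{2cp}.\]

\textbf{Step 4:} We show that $|\EE F_2|\le r^p$. Order the late sites and write
\[1-\Theta=\sum_s\theta_s\prod_{s'<s}(1-\theta_{s'}).\]
Fix a tuple and one of these at most $p\ell$ terms. Relabel the orbits so that $s=(1,i)$. Let $\by(v)$ now denote the orbit configuration. We must estimate
\begin{equation}\label{term}
\int_V\varphi(v)\,U(\by(v))\prod_l\psi(f_v^nx^l)\,dv,
\end{equation}
where $U$ is the product of the chosen term and the $p$ cutoffs $\beta\circ\cE$. Thus $U$ is a smooth function on $M^{pn}$ with $\|U\|_{C^k}\le q^{C_k}$.

Write $U=\sum_IU_I$, with $U_I=U\xi_I$. If $U_I\not\equiv0$, Lemma \ref{control} applies to $I$ and the site $s$, and gives a map $Z$. Identify its domain isometrically with $\R^d$, and fix a smooth probability density $b$ supported in the open unit ball. Put $v(t)=v+\sqrt r\,Zt$. By translation invariance, \eqref{term} equals $\int_V\sum_IT_I(v)\,dv$, where
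\[T_I(v)=\int b(t)\,\varphi(v(t))\,U_I\big(\by(v(t))\big)\prod_l\psi(f^n_{v(t)}x^l)\,dt.\]

Fix $v$ and $I$, and suppose that this integrand is nonzero at $t=t^0$. Put
\[f_*=f_{v(t^0)},\qquad y=f_*^ix^1,\qquad \Phi(t)=f_*^{-1}f_{v(t)}(y).\]
By \eqref{move}, applied to $v(t)$ and $v(t')$, the distance $|\Phi(t)-\Phi(t')|$ is comparable to $\sqrt r\,|t-t'|$. The derivatives of $\Phi$ of order $k$ are at most $q^{C_k}(\sqrt r/a)^k$. So, in a chart at $y$ rescaled by $1/\sqrt r$, the map $\Phi$ is a diffeomorphism of the unit ball onto its image, and it and its inverse have bounded derivatives of each order.

Let $\widehat\by(t)$ be obtained from $\by(v(t^0))$ by replacing the entry $(1,i+j)$ by $f_*^j\Phi(t)$, for each $j\ge1$. Since the site is late, $\widehat\by(t)$ differs from $\by(v(t^0))$ by at most $CL^\ell\sqrt r\le a/2$. Thus \eqref{fix} applies at every site other than $s$. By induction along the orbits, $\by(v(t))-\widehat\by(t)$ is negligible. Likewise the endpoints are $f_*^{n-i}\Phi(t)$ and $f_*^nx^l$ for $l\ge2$, up to negligible errors. In particular, $\by(v)$ is within $2a$ of $I$. Up to a negligible error,
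\[T_I(v)=\prod_{l\ge2}\psi(f_*^nx^l)\int W_0(t)\,\psi\big(f_*^{n-i}\Phi(t)\big)\,dt,\qquad W_0(t)=b(t)\,\varphi(v(t))\,U_I(\widehat\by(t)).\]

The function $W_0$ has bounded derivatives of each order. Indeed, each derivative of $\varphi$ or $U_I$ costs a factor $O(a^{-2})$, while each derivative of $v(t)$ or $\widehat\by(t)$ gains a factor $O(r^{1/3})$. Let $W$ be the density, with respect to $m$, of the image of $W_0\,dt$ under $f_*^{n-i}\circ\Phi$. Then
\[\|W\|_{C^A}\le Cr^{-d/2}\big(L^\ell/\sqrt r\big)^A\le Cr^{-d/2-2A/3}.\]
By \eqref{vanish}, $|T_I(v)|\le Cr^{A/3-2dp}$.

For each $v$, at most $C_0^{pn}$ itineraries contribute, and none does unless $|v|\le a+2a^2$. Using \eqref{ball}, summing over the late sites and integrating over the tuple, we get
\[|\EE F_2|\le C\ell\,C_0^{pn}\,r^{A/3-2dp}.\]
The numbers $C_0$, $p$ and $n_0$ do not depend on $A$. We can therefore fix $A$ so large that this is at most $r^p$ for large $q$. With Step 3, this proves \eqref{moment}.
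\end{proof}

\begin{proof}[Proof of Theorem \ref{random}]
The bound on $h^{\pm1}$ was obtained after \eqref{defh}. The rest follows from Theorems \ref{H3} and \ref{criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal R^u\subset\PH$ be the set of maps whose only $u$-measure is $m$, and define $\mathcal R^s$ similarly. By Proposition \ref{conseq}, both are $G_\delta$ sets, and the maps in their intersection satisfy (1)--(3). By Baire's theorem it remains to show that each is dense.

It suffices to approximate a map $f_0\in\PH$ that is holomorphic on some $M_{\kappa'}$ with $\kappa<\kappa'<\kappa_0$. Fix $\kappa''\in(\kappa,\kappa')$. If $h$ is conservative and $\|h^{\pm1}-\id\|_{\kappa''}$ is small, the maps $f_0\circ h^{\pm1}$ belong to $\PH$ and are close to $f_0$. Theorem \ref{random} gives such an $h$ with $f_0\circ h\in\mathcal R^u$.

Applied to $f_0^{-1}$, the same theorem gives such an $h$ for which $m$ is the only $u$-measure of $f_0^{-1}\circ h$. The inverse of this map is conjugate by $f_0$ to $f_0\circ h^{-1}$. Hence $f_0\circ h^{-1}\in\mathcal R^s$.
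\end{proof}

\appendix
\section{Iterates of unstable graphs}\label{appA}
Let $D$ be a $u$-graph, let $f\in\cF$, and put $D_i=f^i(D)$. We use the standard curvature and distortion bounds for discs tangent to an expanding dominated cone field; see \cite[Section 2]{ABV} and \cite[Chapter 11]{BDV}. They state the following, uniformly in $i\ge0$.
\begin{itemize}
\item $D_i$ is tangent to the unstable cones, and its tangent planes are uniformly H\"older.
\item $f^{-1}:D_{i+1}\to D_i$ contracts lengths by the factor $\lambda$.
\item For $j\le i$, the Jacobian of $f^{-j}$ along $D_i$ varies by a bounded factor on each intrinsic ball of radius at most $1$.
\end{itemize}
Write $\mathrm d$ for the Riemannian distance on $M$, and fix a small $\rho_0>0$. An intrinsic ball of radius $t\le\rho_0$ that does not reach the boundary of $D_i$ has volume comparable to $t^{d_u}$. On it, the intrinsic distance is at most $\lambda^{-1/2}\mathrm d$. We call such a ball, with its normalized volume, a \emph{disc of radius $t$}.

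Let $S\subset D_j$, and let $S^t$ be its intrinsic $t$-neighborhood. Cover $f^i(S)$ by the discs $\sigma_k$ of radius $t$ centered at a maximal $t$-separated subset. These have bounded overlap, so bounded distortion gives
\begin{equation}\label{cover}
f^i_*(\vol|_S)\le\sum_kc_k\sigma_k,\qquad \sum_kc_k\le C\vol\big(S^{\lambda^it}\big).
\end{equation}
In particular:
\begin{itemize}
\item[$(*)$] If $\sigma$ is a plaque of size $\rho$ or a disc of radius $\rho$, and $\lambda^i\le\rho$, then $f^i_*\sigma$ is bounded by a combination of discs of radius $\rho_0$ with total weight at most $C$.
\end{itemize}
Below we cover at most twice at each of an increasing sequence of times. The preimages in $D$ of all the discs used then lie within $2\rho_0/(1-\lambda)$ of the initial plaque. For small $\rho_0$ the boundary is therefore never reached.

\begin{proof}[Proof of Lemma \ref{geom}]
(a) Apply $(*)$ at time $j$. Suppose that two points $y,y'$ of one disc are each within $t$ of their images under $f^{i-j}$. Then
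\[\mathrm d(y,y')\le Ct+\mathrm d(f^{i-j}y,f^{i-j}y')\le Ct+\lambda^{1/2}\,\mathrm d(y,y').\]
So these points form a set of diameter at most $Ct$, and hence of measure at most $Ct$.

For the second bound put $l=\lfloor\log(1/t)/(3\log L)\rfloor$, so that $\lambda^l\le Ct^{9\gamma}$. Assume that $\lambda^{j-i-l}\le t$, and apply $(*)$ at time $j-l$. On each disc, the position at time $i$ is constant up to $Ct$. So the event is contained in the set $S$ of points of the disc that $f^l$ maps into a certain ball of radius $Ct$. The set $S$ has diameter at most $CL^lt$, also in the intrinsic distance. Hence $f^l(S)$ has intrinsic diameter at most $CL^{2l}t\le Ct^{1/3}$. It therefore lies in a single disc, as well as in a ball of radius $Ct$, and has volume at most $Ct$. It follows that $\vol(S)\le C\lambda^lt\le Ct^{1+9\gamma}$.

(b) Put $J=\lceil\log t/\log\lambda\rceil$ and $k'=\lceil k/J\rceil$. Among any $k$ times one can choose $i_1<\dots<i_{k'}$ with gaps at least $J$. There are at most $n^{k'}$ choices. Fix one, and apply $(*)$ at time $i_1$.

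In each disc, the set of points within $t$ of $Y$ has a $t$-neighborhood of volume at most $C\,\#Y\,t$. By \eqref{cover} with $i=0$, the part of $f^{i_1}_*\sigma$ within $t$ of $Y$ is bounded by a combination of discs of radius $t$ with total weight at most $C\,\#Y\,t$. Since $\lambda^J\le t$, the same argument applies to each of these discs at time $i_2$, and so on. For small $t$, the measure in question is thus at most
\[(Cn\,\#Y\,t)^{k'}\le t^{k'/3}\le t^{k/(3J)}\le\lambda^{k/6}.\qedhere\]
\end{proof}

\section{Proofs of Theorem \ref{criterion} and Proposition \ref{conseq}}\label{appB}

\begin{proof}[Proof of Theorem \ref{criterion}]
Fix a stable chart, and write $\zeta(x)$ for the label of the local stable leaf through $x$. Let $\Psi_{q,\zeta}$ be the density of $\nu^s_\zeta*K_r$ with respect to $m$. Put $\psi_{q,\zeta}=\Psi_{q,\zeta}-\Psi_{2q,\zeta}$. This is the function $\psi_\tau$ for $\tau=\nu^s_\zeta$. For a $u$-measure $\mu$ define
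\[H_q(\zeta)=\int\Psi_{q,\zeta}\,d\mu.\]
The function $H_q$ is continuous, and $|H_q|\le Ce^{dq}$. The measure $f^{-n}_*\mu$ is also a $u$-measure. Decomposing it by \eqref{disint} and applying {\bf(H3)}, we get for large $q$
\begin{equation}\label{diff}
|H_q(\zeta)-H_{2q}(\zeta)|\le Cr^c+\int|\psi_{q,\zeta}|\cdot(1-\chi)\circ f^{-n}\,d\mu.
\end{equation}
The constants and the threshold for $q$ do not depend on $\mu$. Recall that $q$ runs over powers of $2$, so $\sum_qq^{-\gamma}$ is a geometric series.

\textbf{Step 1:} A set $S\in\cB^u\cap\cB^s$ of positive measure has full measure.

Take $\mu=m|_S/m(S)$. The measure $|\psi_{q,\zeta}|\,m$ is bounded by a mixture of small translates of $\nu^s_\zeta$ with bounded total weight. Each translate is at most $C$ times an $s$-plaque of size $2$. By \eqref{bad}, the right side of \eqref{diff} is at most $Cq^{-\gamma}/m(S)$ for all $\zeta$. So $H_q$ converges uniformly to a continuous function $H$.

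If $\nu^s_\zeta$-almost every point is a Lebesgue point of $1_S$, then $H(\zeta)=\nu^s_\zeta(S)/m(S)$ by dominated convergence. By \eqref{disint} for the $s$-measure $m$, this applies to $\zeta=\zeta(x)$ for almost every $x$ in the core. Since $S\in\cB^s$, we obtain
\[1_S(x)=m(S)\,H(\zeta(x))\big/\nu^s_{\zeta(x)}(M)\quad\text{for almost every $x$ in the core.}\]
The right side is continuous on the core. The cores cover the connected manifold $M$, so $1_S$ is constant almost everywhere.

\textbf{Step 2:} For all large $q$, every $u$-measure $\mu$ and every Borel set $S$ satisfy
\begin{equation}\label{ac}
\mu(S)\le Ce^{dq}m(S)+Cq^{-\gamma}.
\end{equation}

Let $\widehat m$ be the measure described after \eqref{disint}, for $m$ and the stable chart. Since $\int\nu^s_\zeta\,d\widehat m=\vartheta m$, the function $\int|\psi_{q,\zeta}|\,d\widehat m(\zeta)$ is bounded by a constant. Integrate \eqref{diff} against $\widehat m$. Using \eqref{disint} for $f^{-n}_*\mu$ and the first inequality in \eqref{bad}, we get $\|H_q-H_{2q}\|_{L^1(\widehat m)}\le Cq^{-\gamma}$. So $H_q$ converges in $L^1(\widehat m)$ to some $H$, and $\|H-H_q\|_{L^1(\widehat m)}\le Cq^{-\gamma}$.

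Let $b$ be a continuous function of $\zeta$ with values in $[0,1]$. The function $\int b(\zeta)\Psi_{q,\zeta}\,d\widehat m(\zeta)$ is the density of $(\vartheta\cdot b\circ\zeta\;m)*K_r$. It converges uniformly to $\vartheta\cdot b\circ\zeta$. Therefore
\begin{equation}\label{ui}
\int\vartheta\cdot b\circ\zeta\,d\mu=\int bH\,d\widehat m\le Ce^{dq}\int b\,d\widehat m+Cq^{-\gamma}.
\end{equation}
Now let $g:M\to[0,1]$ be continuous. The oscillation of $g\circ f^j$ on local stable leaves tends to $0$ uniformly as $j\to\infty$. Apply \eqref{ui} to the $u$-measure $f^{-j}_*\mu$ and to $b(\zeta)=g(f^j(0,\zeta))$. Sum over the charts and let $j\to\infty$. Since $m$ is invariant, this gives
\[\int g\,d\mu\le Ce^{dq}\int g\,dm+Cq^{-\gamma}.\]
Then \eqref{ac} follows by regularity of the measures.

\textbf{Step 3:} By \eqref{ac}, every $u$-measure is absolutely continuous with respect to $m$. Fix a large $q$ with $Cq^{-\gamma}\le1/2$, and apply \eqref{ac} to $\mu=m|_S/m(S)$ with $S\in\cB^u$. We find that the sets of positive measure in $\cB^u$ have measure bounded away from zero. So $\cB^u$ is generated, modulo null sets, by finitely many atoms, which $f$ permutes.

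An atom is invariant under a power of $f$. By Hopf's argument it lies in $\cB^s$, and by Step 1 it has full measure. Thus $\cB^u$ is trivial. The density of a $u$-measure is $\cB^u$-measurable, and hence equal to $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{conseq}]
Suppose that $m$ is the only $u$-measure. Then $\cB^u$ is trivial. The Pinsker $\sigma$-algebra of $(f,m)$ is contained in $\cB^u$ modulo null sets (see \cite{BP} and \cite{BW}). So $(f,m)$ has the Kolmogorov property.

Fix $x\in M$. Let $\sigma_j$ be the probability on the ball of radius $\rho_0$ around $f^{-j}x$ in its strong unstable leaf, with density proportional to $\Delta$. Then $f^j_*\sigma_j$ is carried by the leaf of $x$, and its density is again proportional to $\Delta$. The local leaves that its support meets but does not contain carry mass $O(\lambda^j)$, because their preimages lie within $C\lambda^j$ of the boundary of the ball. Hence every weak limit of $f^j_*\sigma_j$ satisfies \eqref{disint}, and so equals $m$. It follows that the leaf of $x$ is dense.

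Finally, $\nu^u_\zeta$ depends continuously on $(f,\zeta)$. By \eqref{disint} and compactness, the set of pairs $(f,\mu)$ with $\mu$ a $u$-measure of $f$ is closed. Fix a metric for the weak topology on probability measures. For each $k$, the maps all of whose $u$-measures are at distance less than $1/k$ from $m$ form an open set. The intersection of these sets is the required $G_\delta$ set. The stable case follows by passing to $f^{-1}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABV} J. F. Alves, C. Bonatti and M. Viana, SRB measures for partially hyperbolic systems whose central direction is mostly expanding, \emph{Invent. Math.} 140 (2000), 351--398.
\bibitem{AU} F. Argentieri and A. Ulliana, Advances on stable ergodicity of toral automorphisms, arXiv:2603.23778.
\bibitem{ABW} A. Avila, J. Bochi and A. Wilkinson, Nonuniform center bunching and the genericity of ergodicity among $C^1$ partially hyperbolic symplectomorphisms, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009), 931--979.
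\bibitem{ACW} A. Avila, S. Crovisier and A. Wilkinson, $C^1$ density of stable ergodicity, \emph{Adv. Math.} 379 (2021), 107496.
\bibitem{ACW2} A. Avila, S. Crovisier and A. Wilkinson, Minimality of strong foliations of Anosov and partially hyperbolic diffeomorphisms, arXiv:2504.01085.
\bibitem{AV} A. Avila and M. Viana, Stable accessibility with 2-dimensional center, \emph{Ast\'erisque} 416 (2020).
\bibitem{BDV} C. Bonatti, L. J. D\'iaz and M. Viana, \emph{Dynamics Beyond Uniform Hyperbolicity}, Springer, 2005.
\bibitem{BP} M. Brin and Ya. Pesin, Partially hyperbolic dynamical systems, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 38 (1974), 170--212.
\bibitem{BT} H. Broer and F. Tangerman, From a differentiable to a real analytic perturbation theory, applications to the Kupka Smale theorems, \emph{Ergodic Theory Dynam. Systems} 6 (1986), 345--362.
\bibitem{BW} K. Burns and A. Wilkinson, On the ergodicity of partially hyperbolic systems, \emph{Ann. of Math.} 171 (2010), 451--489.
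\bibitem{CL} Q. Chen and R. de la Llave, Analytic genericity of diffusing orbits in a priori unstable Hamiltonian systems, arXiv:2103.03847.
\bibitem{Co} B. Cooper, Stable ergodicity of expanding on average partially hyperbolic diffeomorphisms with two-dimensional center, arXiv:2610.24946.
\bibitem{COP} S. Crovisier, D. Obata and M. Poletti, Uniqueness of $u$-Gibbs measures for hyperbolic skew products on $\T^4$, arXiv:2209.09151.
\bibitem{DZ} A. Delshams and K. Zhang, Generic global diffusion for analytic uncoupled a priori unstable systems, arXiv:2412.11349.
\bibitem{GT} V. Gelfreich and D. Turaev, Arnold diffusion in a priori chaotic symplectic maps, \emph{Comm. Math. Phys.} 353 (2017), 507--547.
\bibitem{Gr} H. Grauert, On Levi's problem and the imbedding of real-analytic manifolds, \emph{Ann. of Math.} 68 (1958), 460--472.
\bibitem{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.
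\bibitem{HS} V. Horita and M. Sambarino, Stable ergodicity and accessibility for certain partially hyperbolic diffeomorphisms with bidimensional center leaves, \emph{Comment. Math. Helv.} 92 (2017), 467--512.
\bibitem{In} A. E. Ingham, Some trigonometrical inequalities with applications to the theory of series, \emph{Math. Z.} 41 (1936), 367--379.
\bibitem{KH} V. Kaloshin and B. Hunt, Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I, \emph{Ann. of Math.} 165 (2007), 89--170.
\bibitem{LP} M. Leguil and L. P. Pi\~neyr\'ua, Accessibility for dynamically coherent partially hyperbolic diffeomorphisms with 2D center, arXiv:2112.12762.
\bibitem{LZ} M. Leguil and Z. Zhang, $C^r$-prevalence of stable ergodicity for a class of partially hyperbolic systems, \emph{J. Eur. Math. Soc.} 24 (2022); arXiv:1507.03556.
\bibitem{NP} M. Nassiri and E. Pujals, Robust transitivity in Hamiltonian dynamics, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 45 (2012), 191--239.
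\bibitem{Pa} J. Paradela, Robustly transitive behavior in symplectic dynamics, arXiv:2605.15922.
\bibitem{PSc} Y. Peres and W. Schlag, Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions, \emph{Duke Math. J.} 102 (2000), 193--251.
\bibitem{PSi} Ya. Pesin and Ya. Sinai, Gibbs measures for partially hyperbolic attractors, \emph{Ergodic Theory Dynam. Systems} 2 (1982), 417--438.
\bibitem{PS1} C. Pugh and M. Shub, Stably ergodic dynamical systems and partial hyperbolicity, \emph{J. Complexity} 13 (1997), 125--179.
\bibitem{PS2} C. Pugh and M. Shub, Stable ergodicity and julienne quasi-conformality, \emph{J. Eur. Math. Soc.} 2 (2000), 1--52.
\bibitem{RRU} F. Rodriguez Hertz, M. A. Rodriguez Hertz and R. Ures, Accessibility and stable ergodicity for partially hyperbolic diffeomorphisms with 1D-center bundle, \emph{Invent. Math.} 172 (2008), 353--381.
\bibitem{Ts} M. Tsujii, Physical measures for partially hyperbolic surface endomorphisms, \emph{Acta Math.} 194 (2005), 37--132.
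\end{thebibliography}
\end{document}
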